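\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{stmaryrd}
\usepackage{hyperref}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\N{{\mathbb N}}
\newcommand\PP{{\mathbb P}}
\renewcommand\O{{\mathcal O}}
\newcommand\hO{\widehat{\mathcal O}}
\newcommand\F{{\mathcal F}}
\newcommand\A{{\mathcal A}}
\newcommand\Af{{\mathcal A}^{\mathrm f}}
\newcommand\m{{\mathfrak m}}
\newcommand\lb{\llbracket}
\newcommand\rb{\rrbracket}
\newcommand\x{{\mathbf x}}
\newcommand\z{{\mathbf z}}
\newcommand\one{{\mathbf 1}}
\newcommand\pr{\operatorname{pr}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Gr{\operatorname{r}}
\newcommand\lgw{\longrightarrow}
\newcommand\wdh{\widehat}
\newcommand\wdt{\widetilde}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\phi{\varphi}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

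\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmMain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Formal and convergent first integrals]{Formal and convergent first integrals in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32S65; Secondary 13J05, 32B05, 32M25, 32S45}

\begin{abstract}
We prove that a germ of singular holomorphic foliation of codimension two with two independent formal first integrals has two independent holomorphic first integrals. No assumption is made on the singular locus or on the linear part. This extends the theorem of Mattei and Moussu on codimension one foliations and answers a question of Cerveau. The statement is false in every higher codimension: we give a polynomial vector field on $\C^4$ with three independent formal first integrals and no non-constant holomorphic one. In arbitrary codimension, we show that a full set of formal first integrals confines the leaves to analytic sets of the same dimension and of bounded volume, and that convergence holds when these integrals define an equidimensional map. The positive results rest on Gabrielov's rank Theorem.
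\end{abstract}

\maketitle

\section{Introduction}

This article determines the codimensions in which every singular holomorphic foliation with a full set of formal first integrals has a full set of convergent ones. We first recall where the question comes from.

Let $\F$ be a germ of holomorphic foliation of codimension $q$ at the origin of $\C^n$. If the origin is a regular point, the Frobenius Theorem provides $q$ independent first integrals. At a singular point one can look for first integrals as power series, and the problem is then to make them converge. Malgrange \cite{Ma1,Ma2} solved it when $\F$ is given by holomorphic $1$-forms $\omega_1,\ldots,\omega_q$ whose wedge product vanishes in codimension at least two, and which generate the same formal module as the differentials of $q$ formal series. For $q=1$, Mattei and Moussu \cite{MM} removed all such assumptions: a non-constant formal first integral always yields a holomorphic one.

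Cerveau asked whether a vector field on $(\C^3,0)$ with one, or with two, formal first integrals has holomorphic ones. Belotto da Silva, Klime\v{s}, Rebelo and Reis \cite{BKRR} showed that one is not enough. The case of two independent formal first integrals, which is the analogue in codimension two of the situation of \cite{MM}, is stated as open in \cite{BKRR} and in \cite{Re}. It was known under Malgrange's assumptions, and for a class of vector fields with non-degenerate linear part \cite{Ar}. We answer the question in every dimension and codimension (see Theorems \ref{thm:two}, \ref{thm:equi} and \ref{thm:example} for precise statements):

\begin{thmMain}
Let $1\leq q<n$. The following statement holds if and only if $q\leq 2$: every germ of holomorphic foliation of codimension $q$ on $(\C^n,0)$ with $q$ independent formal first integrals has $q$ independent holomorphic first integrals.
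\end{thmMain}

Our starting point is Gabrielov's rank Theorem \cite{Ga}, in the form proved by Belotto da Silva, Curmi and Rond \cite{BCR}. The introduction of \cite{BCR} records that Malgrange's theorem has been used as a substitute for the rank Theorem. We go in the opposite direction. A formal first integral $f$ need not converge, but the rank Theorem shows that the component of $\{f(x)=f(y)\}$ swept out by the leaves does. In codimension two, we use relations of this kind to glue finitely many transversals into a complex surface, which plays the role of the space of leaves. The formal first integrals force a compact curve in this surface to be contractible, and the functions on the contraction are the required convergent first integrals. Neither holonomy nor reduction of singularities of foliations is used.

For algebraic foliations it is classical to obtain rational first integrals from the closures of the leaves, see \cite{GM,Bo}. Blowing up a surface germ and propagating convergence along the exceptional divisor is the scheme of \cite[\S\S 4--5]{BCR}.

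\subsection{The convergence Theorems}

Set $X=(\C^n,0)$ and $\x=(x_1,\ldots,x_n)$. A \emph{foliation} $\F$ on $X$ is a $\C\{\x\}$-module of germs of holomorphic vector fields which is closed under the Lie bracket. Its \emph{dimension} $p$ is its rank, and its \emph{codimension} is $q=n-p$. We always assume $1\leq q<n$.

\begin{definition}[First integrals]
The rings of \emph{holomorphic} and of \emph{formal first integrals} of $\F$ are
\[
\A=\{a\in\C\{\x\}\mid v(a)=0\ \ \forall v\in\F\},\qquad
\Af=\{a\in\C\lb\x\rb\mid v(a)=0\ \ \forall v\in\F\}.
\]
Series $f_1,\ldots,f_k$ are \emph{independent} if $df_1\wedge\cdots\wedge df_k\neq0$. We say that $\F$ is \emph{formally completely integrable} if $\Af$ contains $q$ independent elements.
\end{definition}

\begin{theorem}[Convergence in codimension two]\label{thm:two}
Let $\F$ be a formally completely integrable foliation of codimension $2$. Then $\A$ is a normal analytic algebra of dimension $2$, and the inclusion $\A\subset\C\{\x\}$ induces an isomorphism from the completion $\wdh\A$ onto $\Af$.
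\end{theorem}

In particular, every formal first integral agrees up to any given order with a holomorphic one, so $\A$ contains two independent elements. The case $n=3$ answers Cerveau's question. In arbitrary codimension we have:

\begin{theorem}[The equidimensional case]\label{thm:equi}
Let $\F$ be a foliation of codimension $q$. Assume that there are $f_1,\ldots,f_q\in\Af$, vanishing at the origin, which generate an ideal of height $q$ in $\C\lb\x\rb$. Then $\A$ is a normal analytic algebra of dimension $q$, it contains $q$ independent elements, and $\wdh\A\simeq\Af$.
\end{theorem}

For $q=1$ the hypothesis only says that $\Af\neq\C$, and we obtain a short proof of the result of Mattei and Moussu quoted above.

\begin{remark}[On the hypothesis of Theorem \ref{thm:equi}]
The form $df_1\wedge\cdots\wedge df_q$ may vanish on a divisor, which Malgrange's theorem excludes. On the other hand, for $q\geq3$ Malgrange's theorem covers some maps which are not equidimensional, so neither result contains the other. Adding $q-3$ parameters to the example in Theorem \ref{thm:example}(1) shows that convergence may fail, for a formally completely integrable foliation, when the maximal ideal of $\Af$ generates an ideal of height $q-2$. For $q\geq 3$ we do not know what happens when this height is $q-1$.
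\end{remark}

\subsection{Applications and variations}

\subsubsection{Closed leaves}
One geometric consequence of formal complete integrability holds in every codimension.

\begin{theorem}[Analyticity of the leaves]\label{thm:leaves}
Let $\F$ be a formally completely integrable foliation of dimension $p$. There are a ball $B$ centered at the origin and a constant $K$ such that every leaf of $\F$ in $B$ is contained in a closed analytic subset of $B$ of pure dimension $p$ and of volume at most $K$.
\end{theorem}

\subsubsection{Smooth first integrals}
Theorem \ref{thm:two} has the following real counterpart.

\begin{corollary}
If a real-analytic foliation of codimension $2$ on $(\R^n,0)$ has $C^\infty$ first integrals $F_1,F_2$ such that $dF_1\wedge dF_2$ is not flat at $0$, then it has two independent real-analytic first integrals.
\end{corollary}

\begin{proof}
Approximate the Taylor series of $F_1$ and $F_2$ by holomorphic first integrals of the complexified foliation, and take the real parts of their coefficients.
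\end{proof}

\subsection{Examples}
Consider the polynomial vector field on $\C^4$
\begin{equation}\label{eq:xi}
\xi=\sum_{i=1}^3x_i^4\frac{\partial}{\partial x_i}
+w\Big(3w\,x_1^2x_2^2x_3^2-2(x_1^3+x_2^3+x_3^3)\Big)\frac{\partial}{\partial w}.
\end{equation}

\begin{theorem}[Divergence in codimension at least three]\label{thm:example}\hfill
\begin{enumerate}
\item At the origin, $\xi$ has three independent formal first integrals, and all of its holomorphic first integrals are constant.
\item For all $3\leq q<n$, there is a formally completely integrable foliation of codimension $q$ on $(\C^n,0)$, generated by polynomial vector fields, with $\A=\C$.
\end{enumerate}
\end{theorem}

\begin{remark}[Connection with Hilbert's fourteenth problem]
The field $\xi$ comes from Roberts' counterexample \cite{Ro}, the derivation $\sum x_i^3\partial_{s_i}+(x_1x_2x_3)^2\partial_t$. That derivation translates the four functions $s_i/x_i^3$ and $t/(x_1x_2x_3)^2$ at the same speed; monomial presentations of this kind are also used by Kuroda \cite{Ku}. We write the same translation in the coordinates obtained by setting $s_i=1$ and $w=1/t$. In this light, Theorem \ref{thm:two} is an analytic counterpart of Zariski's finiteness theorem in transcendence degree two \cite{Za}.
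\end{remark}

Theorems \ref{thm:leaves}, \ref{thm:equi}, \ref{thm:two} and \ref{thm:example} are proved in \S\S\ref{ssec:graph}, \S\S\ref{ssec:equi}, \S\ref{sec:two} and \S\ref{sec:example}, respectively.

\section{Ranks and correspondences}

\subsection{General properties}

All analytic germs are reduced. We write $\O_M$ for the local ring of a germ $M$ and $\hO_M$ for its completion, which is a domain when $M$ is irreducible. If $\Phi:M\lgw S$ is a holomorphic map germ and $a\in\hO_S$, we write $a\circ\Phi$ for $\wdh\Phi^*(a)$. For irreducible $M$ and $S$, we denote by $\Gr(\Phi)$ the generic rank of $\Phi$, and we call $\Phi$ \emph{dominant} if $\Gr(\Phi)=\dim S$. A composition of dominant maps is dominant. We use the following results of Gabrielov \cite{Ga}; see \cite[Theorems 1.4 and 1.6, Proposition 2.1]{BCR}.

\begin{theorem}[Gabrielov]\label{thm:Gab}
Let $\Phi:M\lgw S$ be a holomorphic map of irreducible germs.
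\begin{enumerate}
\item We have $\Gr(\Phi)\leq\dim\hO_S/\Ker(\wdh\Phi^*)$. If equality holds, then $\Ker(\wdh\Phi^*)$ is generated by $\Ker(\Phi^*)$.
\item If $\Phi$ is dominant, then $\wdh\Phi^*$ is injective, and $a\in\hO_S$ converges whenever $a\circ\Phi$ does.
\end{enumerate}
\end{theorem}

Part (1) enters only through the next lemma.

\begin{lemma}[Convergent components of a formal fiber product]\label{lem:key}
Let $S$, $S'$ be smooth germs, let $f\in(\hO_S)^q$ be independent, and let $f'\in(\hO_{S'})^q$. Let $J\subset\hO_{S\times S'}$ be the ideal generated by the $f_k\circ\pr_1-f'_k\circ\pr_2$, and set $d=\dim S+\dim S'-q$. Let $\Phi=(\Phi_1,\Phi_2):M\lgw S\times S'$ be holomorphic, with $M$ irreducible. Assume that
\[
\Phi_1\text{ is dominant},\qquad f\circ\Phi_1=f'\circ\Phi_2,\qquad \Gr(\Phi)\geq d.
\]
Then the irreducible germ $\Gamma$ defined by $\Ker(\Phi^*)$ has dimension $d$. Its ideal generates $\Ker(\wdh\Phi^*)$, which is a minimal prime of $J$. Moreover, $\Gamma$ is invariant under every holomorphic vector field which preserves $J$.
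\end{lemma}

\begin{proof}
Set $\mathfrak p=\Ker(\wdh\Phi^*)\supset J$. Let $\delta$ be a nonzero $q\times q$ minor of the Jacobian matrix of $f$. It is also a Jacobian minor of the $q$ generators of $J$, and $\delta\notin\mathfrak p$ because $\wdh\Phi_1^*$ is injective. So, for every prime $\mathfrak q$ with $J\subset\mathfrak q\subset\mathfrak p$, these generators are linearly independent in the cotangent space of the regular local ring $(\hO_{S\times S'})_{\mathfrak q}$. Hence $\mathfrak q$ has height at least $q$. It follows that
\[
d\leq\Gr(\Phi)\leq\dim\hO_{S\times S'}/\mathfrak p\leq d .
\]
Thus $\mathfrak p$ has height $q$ and is minimal over $J$, and it is generated by $\Ker(\Phi^*)$ by Theorem \ref{thm:Gab}(1). Finally, in a Noetherian $\Q$-algebra, a derivation which preserves an ideal preserves its minimal primes \cite{Se}.
\end{proof}

\subsection{The graph of the foliation (Proof of Theorem \ref{thm:leaves})}\label{ssec:graph}

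From now on, until the end of \S\ref{sec:two}, $\F$ is formally completely integrable. We fix independent formal first integrals $f=(f_1,\ldots,f_q)$ with $f(0)=0$, and $v_1,\ldots,v_p\in\F$ with $v_1\wedge\cdots\wedge v_p\neq0$. Set
\[
\theta(x,t)=\exp(t_1v_1)\circ\cdots\circ\exp(t_pv_p)(x),\qquad (x,t)\in X\times(\C^p,0).
\]
Since $a\circ\exp(sv)=\sum_k s^kv^k(a)/k!$ for every formal series $a$, we have
\begin{equation}\label{eq:flow}
a(\theta(x,t))=a(x)\qquad\forall a\in\Af.
\end{equation}
The map $(x,t)\mapsto(x,\theta(x,t))$ has generic rank $n+p=2n-q$. Applying Lemma \ref{lem:key} to it, we obtain:

\begin{proposition}[The graph is analytic]\label{prop:graph}
There is an irreducible analytic germ $R\subset X\times X$ of dimension $n+p$ which contains the diagonal, is invariant under $(v,0)$ and $(0,v)$ for all $v\in\F$, and satisfies $a\circ\pr_1=a\circ\pr_2$ in $\hO_R$ for all $a\in\Af$.
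\end{proposition}

Fix finitely many generators of $\F$. Choose an open ball $B$ centered at $0$ such that, on a neighborhood of $\overline B\times\overline B$, the germ $R$ has a pure-dimensional representative which contains the diagonal and is invariant under these generators. Set
\[
R_x=\{y\in B\mid(x,y)\in R\},\qquad B^\circ=\{x\in B\mid\dim R_x=p\}.
\]
The set $B\smallsetminus B^\circ$ has measure zero. For $x\in B^\circ$, the set $R_x$ contains $x$ and has pure dimension $p$. We use two classical facts.

\begin{itemize}
\item In a bounded subanalytic family, the fibers of real dimension at most $k$ have uniformly bounded $k$-dimensional volume \cite{Ha}. So the $R_x$ with $x\in B^\circ$ have volume at most some constant $K$.
\item Say that closed subsets $L_k$ of $B$ \emph{converge} to $L$ if every point of $L$ is the limit of a sequence $y_k\in L_k$, and every compact subset of $B\smallsetminus L$ meets only finitely many $L_k$. This makes the closed subsets of $B$ a compact metrizable space. By Bishop's Theorem \cite{Bi}, \cite[\S\S15--16]{Ch}, a nonempty limit of analytic sets of pure dimension $p$ and volume at most $K$ is again such a set.
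\end{itemize}

We denote by $\mathcal L$ the closure of $\{R_x\mid x\in B^\circ\}$ in this compact space.

\begin{proof}[Proof of Theorem \ref{thm:leaves}]
Given $x\in B$, choose $x_k\in B^\circ$ tending to $x$ such that $R_{x_k}$ converges to some $L\in\mathcal L$. Then $x\in L$. The sets $R_{x_k}$ are invariant under the local flows of the generators of $\F$ in $B$, hence so is $L$. Therefore $L$ contains the leaf through $x$.
\end{proof}

\subsection{Transversals and correspondences}

\begin{definition}[Transversal]
A \emph{transversal} is (the germ at $0$ of) a linear subspace $T\subset\C^n$ of dimension $q$ such that $f|_T$ is independent and $v_1\wedge\cdots\wedge v_p$ does not vanish identically on $T$.
\end{definition}

\begin{lemma}[Basic properties]\label{lem:transversal}
The transversals contain a nonempty Zariski open subset of the Grassmannian. If $T$ is a transversal, then $\theta:T\times(\C^p,0)\lgw X$ is dominant, and the restriction map $\Af\lgw\hO_T$ is injective.
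\end{lemma}

\begin{proof}
Let $\omega$ be the homogeneous part of lowest degree of $df_1\wedge\cdots\wedge df_q$, and let $\mathcal E$ be the Euler vector field. As $\omega$ is closed, $d(\iota_{\mathcal E}\omega)$ is a positive multiple of $\omega$, so $\iota_{\mathcal E}\omega\neq0$. Hence $\omega_x(x,e_2,\ldots,e_q)\neq0$ for some $x,e_2,\ldots,e_q\in\C^n$, and $\omega$ restricts non-trivially to their span. The first assertion follows.

Let $T$ be a transversal. Over the fraction field of $\hO_T$, the vectors $v_1,\ldots,v_p$ are linearly independent and lie in the kernel of $df$, while $df$ is injective on the tangent space of $T$. So the $v_i$ and this tangent space span the whole space, and $\theta$ is dominant. The last assertion follows from \eqref{eq:flow} and Theorem \ref{thm:Gab}(2).
\end{proof}

\begin{definition}[Correspondence]
Let $T$ be a transversal, and let $S$ be either $X$ or a transversal. A holomorphic map $\Phi=(\Phi_1,\Phi_2):M\lgw S\times T$, with $M$ an irreducible germ, is \emph{compatible} if $\Phi_1$ is dominant and $a\circ\Phi_1=a\circ\Phi_2$ for all $a\in\Af$. A \emph{correspondence} in $S\times T$ is an irreducible analytic subgerm whose inclusion is compatible.
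\end{definition}

\begin{lemma}[Finiteness of correspondences]\label{lem:corr}\hfill
\begin{enumerate}
\item If $\Phi$ is compatible, then $\Phi_2$ is dominant and $\Phi$ factors through a correspondence.
\item There are finitely many correspondences in $S\times T$, all of dimension $\dim S$.
\item The correspondences in $X\times T$ are invariant under $(v,0)$ for all $v\in\F$, and one of them contains the diagonal of $T\times T$.
\end{enumerate}
\end{lemma}

\begin{proof}
To see that $\Phi_2$ is dominant we may assume that $M$ is smooth, by resolution of singularities. By the chain rule and the injectivity of $\wdh\Phi_1^*$, the tuple $f\circ\Phi_1$ is independent. It equals $f\circ\Phi_2$, so $\Phi_2$ has generic rank $q$.

Next, Lemma \ref{lem:key} applies to every compatible map, with $d=\dim S$, and the resulting germ $\Gamma$ is a correspondence. Applied to the inclusion of a correspondence, it gives the dimension and the invariance. It also gives the finiteness, because $J$ has finitely many minimal primes. Finally, the map $(y,t)\mapsto(\theta(y,t),y)$ on $T\times(\C^p,0)$ is compatible, and its image contains the diagonal.
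\end{proof}

\section{Reduction to transversals}

\subsection{The equidimensional case (Proof of Theorem \ref{thm:equi})}\label{ssec:equi}

Let $f$ be as in Theorem \ref{thm:equi}. For a generic linear subspace $T$ of dimension $q$, the tuple $f|_T$ is a system of parameters of $\hO_T$, and in particular it is independent. So $\F$ is formally completely integrable, and we may take $T$ to be a transversal.

Let $G\subset X\times T$ be a correspondence. The ring $\hO_G/(\x)$ is a quotient of $\hO_T/(f|_T)$, so $\pr_1:G\lgw X$ is finite. Let $d$ be its degree, and set
\[
P:\O_T\lgw\O_X,\qquad P(b)=\frac1d\operatorname{Tr}_{G/X}(b\circ\pr_2).
\]
For $v\in\F$, the derivation $(v,0)$ of $\O_G$ extends $v$, commutes with the trace, and kills $b\circ\pr_2$. Hence $P$ takes its values in $\A$. Moreover $P$ is continuous for the Krull topologies, and its extension to the completions satisfies
\[
\wdh P(a|_T)=\frac1d\operatorname{Tr}_{G/X}(a\circ\pr_1)=a\qquad\forall a\in\Af .
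\]
Applying $P$ to the truncations of $a|_T$, we see that $\A$ is dense in $\Af$.

In particular there is $g\in\A^q$ such that $g|_T$ is a system of parameters, and $g$ is then independent. Restriction to $T$ gives inclusions $\C\{g\}\subset\A\subset\O_T$, with $\O_T$ finite over $\C\{g\}$. So $\A$ is an analytic algebra of dimension $q$, and $\wdh\A$ maps isomorphically onto the closure of $\A$ in $\hO_T$. This map factors as $\wdh\A\lgw\Af\lgw\hO_T$. The second arrow is injective, and by density its image lies in that closure. Hence $\wdh\A\simeq\Af$. Finally, an element of the fraction field of $\A$ which is integral over $\A$ lies in $\C\{\x\}$ and is killed by $\F$, so $\A$ is normal. \qed

\subsection{Complete families of transversals}

In general no correspondence is finite over $X$, and the trace is not available. We use several transversals instead.

\begin{definition}[Complete family]
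Transversals $T_1,\ldots,T_m$ form a \emph{complete family} if, for every choice of representatives $G$ of the correspondences in $X\times T_1,\ldots,X\times T_m$, however small, the closure of $\bigcup_G\pr_1(G)$ is a neighborhood of $0$.
\end{definition}

\begin{proposition}\label{prop:complete}
There exists a complete family of transversals.
\end{proposition}

\begin{proof}
\emph{Step I.} We claim that if $T_1,\ldots,T_m$ is not complete, then there is $L\in\mathcal L$ such that $0$ is a non-isolated point of $L\cap T_i$ for every $i$.

Choose representatives for which the definition fails. The complement of the closure of $\bigcup\pr_1(G)$ is then an open set with $0$ in its closure. The components of the germ $R\cap(X\times T_i)$ which dominate $X$ are correspondences, and the other components have representatives whose projections have measure zero. So there are $\varepsilon>0$ and points $x_k\in B^\circ$ tending to $0$ such that
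\begin{equation}\label{eq:miss}
R_{x_k}\cap T_i\cap\{|y|<\varepsilon\}=\emptyset\qquad\forall\, i,k.
\end{equation}
We may assume that $R_{x_k}$ converges to some $L\in\mathcal L$, and then $0\in L$.

Suppose that $0$ is isolated in $L\cap T_i$. Write $\C^n=T_i^\perp\oplus T_i$. There are small balls $B'\subset T_i^\perp$ and $B''\subset T_i$, centered at $0$ and of radius less than $\varepsilon$, such that $L$ does not meet $\overline{B'}\times\partial B''$. For large $k$ neither does $R_{x_k}$. So $R_{x_k}\cap(B'\times B'')$ is proper over $B'$. It contains $x_k$ and has pure dimension $p=\dim B'$, hence it is a branched covering of $B'$. Its fiber over $0$ contradicts \eqref{eq:miss}. This proves the claim.

\emph{Step II.} Let $(T_i)_{i\geq1}$ be a sequence of transversals which is dense in the Grassmannian. Suppose that no family $T_1,\ldots,T_m$ is complete, and let $L_m$ be given by Step I. For $m\geq i$, the connected component of $0$ in $L_m\cap T_i$ is a closed analytic subset of $B$ of positive dimension. It is not compact, so it meets every sphere centered at $0$ contained in $B$. Let $L\in\mathcal L$ be a limit point of $(L_m)$. Then $L\cap T_i$ contains $0$ and meets all these spheres, for every $i$. But $L$ has dimension $p$, so $0$ is isolated in $L\cap T$ for all $T$ in a nonempty open subset of the Grassmannian. This is a contradiction.
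\end{proof}

\subsection{Extension of functions from a complete family}

\begin{proposition}[Extension]\label{prop:extension}
Let $T_1,\ldots,T_m$ be a complete family. Let $b_i\in\O_{T_i}$ be such that, for all $i$ and $j$, we have $b_i\circ\pr_1=b_j\circ\pr_2$ on every correspondence in $T_i\times T_j$. Then there is a unique $b\in\A$ such that $b|_{T_i}=b_i$ for every $i$.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:transversal}. For a correspondence $G\subset X\times T_i$, set $\beta_G=b_i\circ\pr_2\in\O_G$. Let $G'\subset X\times T_j$ be a second one, possibly equal to $G$. Let $M\subset X\times T_i\times T_j$ be a component of $G\times_XG'$ which dominates $X$. The map $M\lgw X\times T_i$ is compatible, so $M$ dominates $T_i$, and thus $M\lgw T_i\times T_j$ is compatible. By Lemma \ref{lem:corr}(1) and the hypothesis, $\beta_G=\beta_{G'}$ on $M$.

Choose small irreducible representatives of the germs $G$ and of all the components of the germs $G\times_XG'$. Choose compact neighborhoods $K'_G\subset\operatorname{int}K_G$ of the origin in $G$, so small that each $K_G\times_XK_{G'}$ is covered by these components. Let $\Sigma\subset\C^n$ be the union of the projections of
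\begin{itemize}
\item the points of the $K_G$ where $\pr_1:G\lgw X$ is not a local biholomorphism;
\item the points of the $K_G\times_XK_{G'}$ which lie on a component not dominating $X$.
\end{itemize}
Since each $G$ has dimension $n$ and dominates $X$, the compact set $\Sigma$ is contained in a countable union of complex submanifolds of dimension at most $n-1$. Its $(2n-1)$-dimensional Hausdorff measure is therefore zero.

By completeness, the compact set $\bigcup_G\pr_1(K'_G)$ contains a ball $B_0$ centered at $0$. For $x\in B_0\smallsetminus\Sigma$, set $b(x)=\beta_G(g)$, where $g$ is any point over $x$ of any $K_G$. By the first paragraph, this does not depend on $G$ or $g$. Taking $g$ in some $K'_G$, we see that $b$ coincides near $x$ with the composite of $\beta_G$ and a local inverse of $\pr_1$. So $b$ is holomorphic and bounded on $B_0\smallsetminus\Sigma$. Closed sets of zero $(2n-1)$-dimensional measure are removable for bounded holomorphic functions \cite{Sh}, \cite[Appendix]{Ch}. Thus $b\in\C\{\x\}$.

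By continuity $b\circ\pr_1=\beta_G$ in $\O_G$ for every $G$. Lemma \ref{lem:corr}(3) now gives $v(b)=0$ for $v\in\F$, and $b|_{T_i}=b_i$.
\end{proof}

\section{Proof of the codimension two Theorem}\label{sec:two}

In this section $q=2$. We fix a complete family $T_1,\ldots,T_m$, and we denote by $T$ the disjoint union of these surface germs. By Proposition \ref{prop:extension}, we have to construct holomorphic functions on $T$ which are invariant under all correspondences. The projections of a correspondence may contract curves, so we first blow up $T$ to make them finite (\S\S\ref{ssec:blowup}). We then form the quotient (\S\S\ref{ssec:quotient}), show that formal first integrals descend to it (\S\S\ref{ssec:descent}), and contract the image of the exceptional curve (\S\S\ref{ssec:contraction}).

We write $\C[f]$ and $\C(f)$ for the ring and the field generated by $f_1,f_2$. As $f|_{T_i}$ is independent, $\C(f)$ embeds in the fraction field of each $\hO_{T_i}$.

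\subsection{Blowing up the transversals}\label{ssec:blowup}

\begin{lemma}[Contracted formal curves]\label{lem:residue}
Let $g_1,g_2\in\C\lb s,t\rb$ be independent, and let $h$ be an irreducible common factor. Then some $\phi\in\C(g_1,g_2)$ is a unit of $\Lambda=\C\lb s,t\rb_{(h)}$ whose residue class does not belong to $\C$.
\end{lemma}

\begin{proof}
Otherwise the $h$-adic valuation restricts to a non-trivial discrete valuation of $\C(g_1,g_2)$ with residue field $\C$. Let $u\in h\Lambda$ be a uniformizer of this restriction. For every $k$, both $g_1$ and $g_2$ are congruent modulo $h^k\Lambda$ to polynomials in $u$. Their Jacobian determinant then lies in $h^{k-1}\Lambda$ for every $k$, so it is zero, a contradiction.
\end{proof}

Apply the lemma to $f|_{T_i}$, for each $i$ and each irreducible common factor of $f_1|_{T_i}$ and $f_2|_{T_i}$. We obtain a finite, possibly empty, list $\phi_1,\ldots,\phi_r\in\C(f)$.

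For each $i$ and $l$, write $\phi_l|_{T_i}=\alpha/\beta$ with $\alpha,\beta$ coprime in $\hO_{T_i}$. The ideal $(\alpha,\beta)$ has finite colength. So there are polynomials $\alpha',\beta'$ congruent to $\alpha,\beta$ modulo $\m\cdot(\alpha,\beta)$, where $\m$ is the maximal ideal, and they generate the same formal ideal. Let
\[
\sigma:\wdt T\lgw T
\]
be, over each $T_i$, the normalized blowing up of the product of these $r$ convergent ideals $(\alpha',\beta')$. Let $C$ be the preimage of the $m$ origins. It is compact, $\sigma$ is an isomorphism outside $C$, and the $r$ ratios $\alpha'/\beta'$ define a holomorphic map $\chi:C\lgw(\PP^1)^r$ with finite fibers.

Let $c\in C$, and write $\hO_c$ for the completed local ring of $\wdt T$ at $c$. In $\hO_c$, one of $\alpha',\beta'$ generates $(\alpha,\beta)$. If it is $\beta'$, then $\phi_l\in\hO_c$ and $\phi_l\equiv\alpha'/\beta'$ modulo $\m\hO_c$; otherwise the same holds for the inverses. So $\phi_l$ has a value $\phi_l(c)\in\PP^1$. We set $\psi_{l,c}=\phi_l-\phi_l(c)$ if this value is finite, and $\psi_{l,c}=1/\phi_l$ otherwise.

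\begin{lemma}[Finiteness after blowing up]\label{lem:primary}
For every $c\in C$, the ideal $(f_1,f_2,\psi_{1,c},\ldots,\psi_{r,c})$ of $\hO_c$ is primary to the maximal ideal.
\end{lemma}

\begin{proof}
Otherwise it is killed by a non-constant formal arc $\gamma:\hO_c\lgw\C\lb\tau\rb$. Say that $c$ lies over $T_i$. If $\gamma$ kills $\m$, then $\gamma$ is an arc in a fiber of $\chi$, which is impossible. So the kernel of $\gamma$ on $\hO_{T_i}$ is generated by an irreducible common factor $h$ of $f_1|_{T_i}$ and $f_2|_{T_i}$. Let $\phi_l=\alpha/\beta$ be the function attached to $h$. Since $\gamma(\psi_{l,c})=0$, the factor $h$ divides either $\beta$, or $\alpha-\lambda\beta$ for some $\lambda\in\C$. This contradicts the choice of $\phi_l$.
\end{proof}

\subsection{The space of leaves}\label{ssec:quotient}

Let $E\subset\wdt T\times\wdt T$ be the union of the strict transforms of all the correspondences in the $T_i\times T_j$. By Lemma \ref{lem:corr}, it is an analytic set of pure dimension $2$ near $C\times C$, and it has two properties:
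\begin{enumerate}
\item[(E1)] Every branch of $E$ at a point of $C\times C$ induces a compatible map to some $T_i\times T_j$.
\item[(E2)] If a map germ to $\wdt T\times\wdt T$, centered at a point of $C\times C$, induces a compatible map to some $T_i\times T_j$, then its image lies in $E$.
\end{enumerate}
For (E2), note that both components of a compatible map are dominant, so its generic points avoid the centers of the blowing ups.

\begin{proposition}[The equivalence relation]\label{prop:relation}
There is an open neighborhood $N$ of $C$ on which $E$ is an equivalence relation whose two projections are open and have discrete fibers.
\end{proposition}

\begin{proof}
Let $M$ be a branch of $E$ at $(c,c')\in C\times C$. By (E1), the two projections give local embeddings of $\hO_c$ and $\hO_{c'}$ into the domain $\hO_M$, and the induced embeddings of fields agree on $\C(f)$. Hence $\phi_l(c)=\phi_l(c')$ for all $l$, and the ideals of Lemma \ref{lem:primary} at $c$ and $c'$ generate the same ideal of $\hO_M$. So both projections of $M$ are finite. A finite map from a pure-dimensional space to a normal space of the same dimension is open \cite{GR}. Thus, near $C\times C$, both projections of $E$ are open with discrete fibers.

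The diagonal of $T_i\times T_i$ is a correspondence, and so is the transpose of a correspondence. Hence $E$ is reflexive and symmetric. For transitivity, consider
\[
E^{(2)}=\{(y_1,y_2,y_3)\mid (y_1,y_2)\in E,\ (y_2,y_3)\in E\}
\]
near a point of $C^3$. Its three projections to $\wdt T$ are finite map germs. The second one is open, being the fiber product of two open maps. So every branch $M$ of $E^{(2)}$ has dimension $2$ and dominates all three factors. By (E1), the three pull-backs to $M$ of any $a\in\Af$ coincide. By (E2), the map $(y_1,y_3)$ sends $M$ into $E$. As $C^3$ is compact, $E$ is transitive on a small enough neighborhood of $C$.
\end{proof}

The next statement is a special case of the theory of open analytic equivalence relations \cite{Ka}. We include the proof, which is short in this case.

\begin{lemma}[The quotient]\label{lem:quotient}
The space $U_0=N/E$ is a normal complex surface, and the quotient map $\pi_0:N\lgw U_0$ is holomorphic and open, with discrete fibers.
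\end{lemma}

\begin{proof}
The projections of $E$ are open, so $\pi_0$ is open. As $E$ is closed in $N\times N$, the space $U_0$ is Hausdorff.

Let $c\in N$. Choose open neighborhoods $N_1\subset N_2$ of $c$, with $N_1$ connected and $N_2$ embedded in some $\C^e$, such that $E\cap(N_1\times N_2)\lgw N_1$ is a finite branched covering, say of degree $d$. Since $N_1$ is normal, the fibers of this covering define a holomorphic map $\lambda:N_1\lgw\operatorname{Sym}^d\C^e$. The support of $\lambda(y)$ is the intersection of $N_2$ with the class of $y$. Thus $\lambda(y)=\lambda(y')$ implies $(y,y')\in E$. The converse holds when $y$ and $y'$ avoid the branch locus, hence always, since such pairs are dense in $E\cap(N_1\times N_1)$.

After shrinking $N_1$, the map $\lambda$ is therefore finite onto a locally closed analytic set $Q$, and it identifies $Q$ with the open subset $\pi_0(N_1)$ of $U_0$. As $N_1\lgw Q$ is open and $N_1$ is locally irreducible, $Q$ is locally irreducible. So its normalization is a homeomorphism. The holomorphic functions on the normalization are the continuous functions whose pull-backs to $N_1$ are holomorphic. This description does not depend on the chart, because outside a thin set $E$ is locally the graph of a biholomorphism. So the charts glue.
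\end{proof}

The set $Z_0=\pi_0(C)$ is compact and analytic, of dimension at most one. From now on we work with germs along $C$ and $Z_0$.

Choose a modification $U\lgw U_0$ over finitely many points of $Z_0$, such that $U$ is smooth and the preimage $Z$ of $Z_0$ is a simple normal crossing divisor. By elimination of indeterminacies, there is a sequence of point blowing ups $\sigma':T'\lgw T$ over the origins, which factors through $\wdt T$, such that $\pi_0$ lifts to a holomorphic map
\[
\pi:T'\lgw U.
\]
Let $C'\subset T'$ be the preimage of the origins. Then $\pi(C')=Z$. Indeed, approach a point of $Z$ by points of $U\smallsetminus Z$. Since $\pi_0$ is open, they lift to points of $N$ tending to a point of $C$, and these accumulate on $C'$ because $T'\lgw\wdt T$ is proper.

\subsection{Descent of formal first integrals}\label{ssec:descent}

\begin{lemma}[Descent at a point]\label{lem:point}
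Let $a\in\Af$. For every $z\in Z$ there is a unique $a_z\in\hO_{U,z}$ such that $a_z\circ\pi=a\circ\sigma'$ in $\hO_{T',c}$ for every $c\in C'\cap\pi^{-1}(z)$.
\end{lemma}

\begin{proof}
Uniqueness holds because the germs of $\pi$ are dominant. For existence, it is enough to prove the same statement for $\pi_0$ at a point $z\in Z_0$, and to pull back.

Let $c_1,\ldots,c_s$ be the points of $C$ over $z$. Their local rings $\O_{c_j}$ are finite extensions of $\O_{U_0,z}$. Let $\Omega$ be the integral closure of $\O_{U_0,z}$ in a finite Galois extension of its fraction field in which all the $\O_{c_j}$ embed, and let $H$ be the Galois group. Then $\Omega$ is the local ring of an irreducible analytic germ. Two embeddings $\iota:\O_{c_j}\lgw\Omega$ and $\iota':\O_{c_k}\lgw\Omega$ over $\O_{U_0,z}$ define a map from this germ to $N\times N$, centered at $(c_j,c_k)$, whose image lies in $E$. By (E1), $\wdh\iota(a\circ\sigma)=\wdh{\iota'}(a\circ\sigma)$. This common value is therefore $H$-invariant, so it belongs to $\wdh\Omega^H=\hO_{U_0,z}$. It has the required property because each $\wdh\iota$ is injective.
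\end{proof}

The series $a_z$ are defined one point at a time. We now show that they fit together along $Z$.

\begin{proposition}[Descent along $Z$]\label{prop:along}
Let $a\in\Af$, and let $D$ be an effective divisor supported on $Z$, with ideal $I_D$. There is a unique global section of $\O_D=\O_U/I_D$ whose Taylor expansion at every $z\in Z$ is $a_z$ modulo $I_D$.
\end{proposition}

\begin{proof}
By faithful flatness of completion, it is enough to prove the following local statement: for every $z\in Z$, there is a holomorphic function $b$ near $z$ such that
\begin{equation}\label{eq:local}
a_{z'}-b\in I_D\,\hO_{U,z'}\qquad\text{for all $z'\in Z$ near $z$.}
\end{equation}
This is trivial for $D=0$. Assume that it holds for $D$, and let us prove it for $D+Y$, where $Y$ is a component of $Z$. We may suppose that $z\in Y$. Let $h$ be a local equation of $D$, and set $e_{z'}=(a_{z'}-b)/h\in\hO_{U,z'}$.

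Choose a component $Y'$ of $C'$ with $\pi(Y')=Y$, and a point $c\in Y'$ over $z$. Say that $Y'$ lies over $T_i$. Let $a^*$ be a polynomial with $a|_{T_i}-a^*\in\m^k$, where $k$ is larger than the order of $h\circ\pi$ along $Y'$. Near $c$, consider the meromorphic function
\[
\frac{a^*\circ\sigma'-b\circ\pi}{h\circ\pi}.
\]
At every $c'\in Y'$ near $c$, it differs from $e_{\pi(c')}\circ\pi$ by a quotient of formal series which has positive order along $Y'$. Hence it has no pole along $Y'$, and its restriction $\varepsilon$ to $Y'$ is a holomorphic function whose Taylor series at every such $c'$ is $(e_{\pi(c')}|_Y)\circ\pi$.

In suitable coordinates at $c$ and $z$, the map $Y'\lgw Y$ is $\tau\mapsto\tau^d$. So $e_z|_Y$ converges to a function $\eta$ with $\varepsilon=\eta\circ\pi$. Consequently $e_{z'}|_Y$ is the Taylor series of $\eta$ at $z'$, for every $z'\in Y$ near $z$. Extend $\eta$ to a neighborhood of $z$ in $U$. Then $b+h\eta$ satisfies \eqref{eq:local} for $D+Y$.
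\end{proof}

\subsection{Contraction (Proof of Theorem \ref{thm:two})}\label{ssec:contraction}

\begin{proposition}[Negativity]\label{prop:negative}
The intersection matrix of the components of $Z$ is negative definite.
\end{proposition}

\begin{proof}
Let $Y_1,\ldots,Y_s$ be the components of one connected component of $Z$. Let $a\in\C[f]$ be nonzero, so that $a_z\neq0$ for every $z$. By Proposition \ref{prop:along} and the identity theorem on $Y_j$, the order $\nu_j(a)$ of $a_z$ along $Y_j$ does not depend on $z\in Y_j$. Set $D_a=\sum\nu_j(a)Y_j$. By the same proposition for $D_a+Y_j$, the series $a_z$ define a nonzero holomorphic section of the line bundle $\O(-D_a)|_{Y_j}$. Therefore
\begin{equation}\label{eq:antinef}
D_a\cdot Y_j\leq0\qquad\forall j.
\end{equation}
Since $f_1(0)=0$, all the coefficients $d_j$ of $D=D_{f_1}$ are positive. For real numbers $c_j$ we have the identity behind Zariski's lemma:
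\[
\Big(\sum_jc_jd_jY_j\Big)^2=\sum_jc_j^2d_j\,(D\cdot Y_j)-\sum_{j<k}(c_j-c_k)^2d_jd_k\,(Y_j\cdot Y_k).
\]
So the intersection form is negative semi-definite. Suppose that it is not definite. By connectedness, its radical is then spanned by $D$. For every $a$ as above we get $D_a\cdot D=0$, so equality holds in \eqref{eq:antinef} for all $j$, and $D_a$ is a multiple of $D$.

Fix $z\in Y_1$. The series $(f_1)_z$ and $(f_2)_z$ vanish on $Y_1$, and they are independent because their pull-backs to $T'$ are. By Lemma \ref{lem:residue}, there are nonzero $a,a'\in\C[f]$ with $\nu_1(a)=\nu_1(a')$ such that $a_z/a'_z$ is non-constant on $Y_1$. Then $D_a=D_{a'}$, and we have two linearly independent sections of the line bundle $\O(-D_a)|_{Y_1}$, which has degree zero. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By Proposition \ref{prop:negative} and Grauert's criterion \cite{Gr}, there is a proper holomorphic map $\kappa:U\lgw V$ onto a normal surface, which contracts each connected component of $Z$ to a point and is an isomorphism elsewhere. Let $\mathcal B$ be the product of the local rings of $V$ at these points. The theorem on formal functions \cite[Chapter III]{BS} gives
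\[
\wdh{\mathcal B}=\varprojlim_k H^0(\O_{kZ}).
\]
By Proposition \ref{prop:along}, every $a\in\Af$ thus defines an element $\overline a\in\wdh{\mathcal B}$ whose pull-back at each $z\in Z$ is $a_z$.

The map $\kappa\circ\pi$ is constant on each connected component of $C'$. So it induces dominant holomorphic map germs $\rho_i:T_i\lgw V$, and every point of $\kappa(Z)$ is some $\rho_i(0)$. By Lemma \ref{lem:point} and the injectivity of pull-back by $\sigma'$,
\begin{equation}\label{eq:factor}
\overline a\circ\rho_i=a|_{T_i}\qquad\forall a\in\Af .
\end{equation}
By construction of $U_0$, we have $\rho_i\circ\pr_1=\rho_j\circ\pr_2$ on every correspondence in $T_i\times T_j$. Proposition \ref{prop:extension} therefore provides a morphism of $\C$-algebras
\[
\Psi:\mathcal B\lgw\A,\qquad\Psi(b)|_{T_i}=b\circ\rho_i\quad\forall i.
\]
It is injective since the $\rho_i$ are dominant. So $\mathcal B$ is a domain, that is, $Z$ is connected and $\mathcal B$ is a normal analytic algebra of dimension $2$.

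The morphism $\Psi$ is local. It extends to $\wdh\Psi:\wdh{\mathcal B}\lgw\Af$, and we still have $\wdh\Psi(b)|_{T_1}=b\circ\rho_1$. By Theorem \ref{thm:Gab}(2), $\wdh\Psi$ is injective. For $a\in\Af$, the series $a$ and $\wdh\Psi(\overline a)$ agree on $T_1$ by \eqref{eq:factor}, so they are equal by Lemma \ref{lem:transversal}. Thus $\wdh\Psi$ is an isomorphism. Finally, if $a$ converges, then $\overline a$ converges by \eqref{eq:factor} and Theorem \ref{thm:Gab}(2). Hence $\Psi$ is an isomorphism as well.
\end{proof}

\section{Divergence in codimension at least three}\label{sec:example}

In this section $\x=(x_1,x_2,x_3)$. We set
\[
z_i=x_i^{-3},\qquad y=w\,x_1^2x_2^2x_3^2,\qquad
\partial=-\frac13\sum_{i=1}^3x_i^4\frac{\partial}{\partial x_i}=\sum_{i=1}^3\frac{\partial}{\partial z_i},
\]
where $\partial$ acts on functions of $\x$. The vector field \eqref{eq:xi} satisfies $\xi(z_i)=-3$ and $\xi(y)=3y^2$. So a series $g=\sum_{k\geq0}a_ky^k$, whose coefficients $a_k$ are Laurent polynomials in $\x$, is killed by $\xi$ if and only if
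\begin{equation}\label{eq:rec}
\partial a_0=0,\qquad\partial a_{k+1}=k\,a_k\quad\forall k\geq0.
\end{equation}
If the $a_k$ are polynomials in $\z=(z_1,z_2,z_3)$, then $g$ lies in $\C\lb\x,w\rb$ if and only if
\begin{equation}\label{eq:deg}
\deg_{z_i}a_k\leq\frac{2k}3\qquad\forall\, i,k.
\end{equation}

\subsection{Formal first integrals}

\begin{proposition}\label{prop:formal}
The vector field $\xi$ has three independent formal first integrals $g_1,g_2,g_3$, all of the form $y+O(w^2)$.
\end{proposition}

\begin{proof}
The polynomials in $\z$ of degree at most $d$ in each variable form a representation $P_d$ of $\mathfrak{sl}_2$, namely the third tensor power of the irreducible representation of dimension $d+1$. The lowering operator is $\partial$, and the homogeneous polynomials of degree $j$ form the weight space $P_d^j$ of weight $2j-3d$. The lowering operator maps onto every space of negative weight. So
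\begin{equation}\label{eq:onto}
\partial:P_d^{j+1}\lgw P_d^j\quad\text{is surjective if }2j<3d.
\end{equation}

Fix $i\in\{1,2,3\}$, and set $a_0=0$, $a_1=1$, $a_2=z_i$. Suppose that $a_k$ has been constructed for some $k\geq2$, homogeneous of degree $k-1$ and satisfying \eqref{eq:deg}. Let $d=\lfloor2(k+1)/3\rfloor$. Then $a_k\in P_d^{k-1}$ and $3d\geq2k>2(k-1)$. By \eqref{eq:onto}, there is $a_{k+1}\in P_d^k$ with $\partial a_{k+1}=ka_k$. We obtain formal first integrals
\[
g_i=y+z_iy^2+O(y^3),\qquad i=1,2,3.
\]
They are independent, because
\[
dg_1\wedge dg_2\wedge dg_3\wedge dy=\big(y^6+O(y^7)\big)\,dz_1\wedge dz_2\wedge dz_3\wedge dy\neq0.\qedhere
\]
\end{proof}

\subsection{A lemma on entire functions}

Set $\one=(1,1,1)$ and $\mu(\z)=\max_{i\neq j}|z_i|^{2/3}|z_j|^{1/3}$. The function $\mu$ is continuous, homogeneous of degree one, and zero on the coordinate axes.

\begin{lemma}\label{lem:entire}
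Let $F$ be an entire function on $\C^3$ with $\partial F=F$. Assume that, for some $c>0$, we have $\log|F(\z)|\leq c\,\mu(\z)+o(|\z|)$ as $|\z|\to\infty$. Then $F=0$.
\end{lemma}

\begin{proof}
Suppose that $F\neq0$. Its regularized indicator
\[
h(\z)=\limsup_{\z'\to\z}\ \limsup_{r\to+\infty}\frac{\log|F(r\z')|}{r}
\]
is plurisubharmonic and positively homogeneous of degree one, with $h(0)=0$ \cite[Chapter 1]{LG}. We have $h\leq c\mu$. Since $F(\z+t\one)=e^tF(\z)$, we also have $h(\z+t\one)=h(\z)+\Re t$. Consider the first two Fourier coefficients
\[
m(\z)=\frac1{2\pi}\int_0^{2\pi}h(e^{i\vartheta}\z)\,d\vartheta,\qquad
s(\z)=\frac1{\pi}\int_0^{2\pi}h(e^{i\vartheta}\z)e^{-i\vartheta}\,d\vartheta .
\]
The sub-mean inequality gives $m\geq0$. Together with $h\leq c\mu$, this shows that the integrals converge absolutely, that $m\leq c\mu$, and that $|s|\leq4c\mu$. Both $m$ and $2m+\Re s$ are plurisubharmonic, being averages of the functions $h(e^{i\vartheta}\z)$ with nonnegative weights. For $\zeta\in\C^*$ and $t\in\C$,
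\begin{equation}\label{eq:equivariance}
m(\zeta\z+t\one)=|\zeta|\,m(\z),\qquad s(\zeta\z+t\one)=\zeta s(\z)+t.
\end{equation}

\emph{Step I: computation of $m$.} Let $\Delta=(z_1-z_2)(z_2-z_3)(z_3-z_1)$. Suppose for instance that $z_1-z_2$ is the factor of smallest modulus, so that $|z_3-z_2|\leq2|z_3-z_1|$. Then
\[
m(\z)=m(z_1-z_2,0,z_3-z_2)\leq c\,|z_3-z_2|^{2/3}|z_1-z_2|^{1/3}\leq2^{1/3}c\,|\Delta(\z)|^{1/3}.
\]
The curve $\Gamma=\{z_3=0,\ \Delta=1\}$ is a smooth projective cubic with three points removed. The restriction of $m$ to $\Gamma$ is subharmonic and bounded, hence equal to a constant $m_0$.

\emph{Step II: $s$ is holomorphic.} Pulling back $2m+\Re s$ by $(\zeta,u)\mapsto\zeta u$, we find that
\[
H(\zeta,u)=2m_0|\zeta|+\Re\big(\zeta s(u)\big)
\]
is plurisubharmonic on $\C^*\times\Gamma$. For each $\zeta$, both $\Re(\zeta s)$ and $\Re(-\zeta s)$ are then subharmonic on $\Gamma$. So $s|_\Gamma$ is harmonic and $H$ is smooth. In a local coordinate $u$ on $\Gamma$ we have $H_{u\bar u}=0$. Since the Levi form of $H$ is positive semi-definite, its off-diagonal entry $H_{\zeta\bar u}=\frac12s_{\bar u}$ vanishes too. Thus $s|_\Gamma$ is holomorphic.

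The map $(\zeta,u,t)\mapsto\zeta u+t\one$ is a local biholomorphism from $\C^*\times\Gamma\times\C$ onto $\{\Delta\neq0\}$. By \eqref{eq:equivariance}, $s$ is holomorphic on this set. As $|s|\leq4c\mu$, it agrees there with a linear form which vanishes on the three coordinate axes, that is, with zero. This contradicts $s(\z+t\one)=s(\z)+t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

\emph{Part (1).} By Proposition \ref{prop:formal}, it remains to show that a holomorphic first integral $g$ of $\xi$ is constant. Give weight $1$ to each $x_i$ and weight $-3$ to $w$. The field $\xi$ is homogeneous, so the homogeneous components of $g$ are holomorphic first integrals. We may therefore assume that
\[
g=\sum_{k\geq0}\gamma_k(\x)w^k,
\]
where $\gamma_k$ is a homogeneous polynomial of degree $\ell+3k$, for a fixed integer $\ell$. As $g$ converges, the coefficients of $\gamma_k$ are bounded by $c_0^{k+1}$ for some $c_0$. The Laurent polynomials $a_k=(x_1x_2x_3)^{-2k}\gamma_k$ satisfy \eqref{eq:rec}.

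We claim that $a_k\in\C[\z]$. By \eqref{eq:rec}, $\partial^{k+1}a_k=0$. Since $\partial$ preserves the exponents of $x_1$ modulo $3$, we may treat separately the terms of $a_k$ in one class modulo $3$. Among these, let $x_1^\nu b(x_2,x_3)$, with $b\neq0$, be the part of highest degree in $x_1$. After applying $\partial^j$, the coefficient of $x_1^{\nu+3j}$ is
\[
(-1/3)^j\,\nu(\nu+3)\cdots(\nu+3j-3)\,b .
\]
It vanishes for large $j$, so $\nu\in\{0,-3,-6,\ldots\}$. The same holds for $x_2$ and $x_3$, which proves the claim.

Thus $a_k$ is a homogeneous polynomial in $\z$ of degree $k-\ell/3$, and it satisfies \eqref{eq:deg}. In particular $a_0$ is constant. Consider the Borel transform
\[
F(\z)=\sum_{k\geq1}\frac{a_k(\z)}{(k-1)!}.
\]
Set $Z_i=\max(1,|z_i|)$, and suppose for instance that $Z_1\geq Z_2\geq Z_3$. By \eqref{eq:deg}, every monomial $\z^\alpha$ of $a_k$ satisfies
\[
|\z^\alpha|\leq(Z_1/Z_2)^{\alpha_1}Z_2^{k-\ell/3}\leq\big(Z_1^{2/3}Z_2^{1/3}\big)^kZ_2^{-\ell/3}.
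\]
There are at most $(k+1)^3$ such monomials, and $Z_1^{2/3}Z_2^{1/3}\leq\mu(\z)+O(1+|\z|^{2/3})$. So $F$ is entire and satisfies the growth condition of Lemma \ref{lem:entire}. By \eqref{eq:rec}, $\partial F=F$. Hence $F=0$. The $a_k$ are homogeneous of distinct degrees, so $a_k=0$ for all $k\geq1$, and $g=a_0$ is constant.

\medskip
\noindent
\emph{Part (2).} Let $r=q-2$. On $\C^{q+1}$, consider
\[
\xi_r=\sum_{i=1}^3x_i^4\frac{\partial}{\partial x_i}
+\sum_{j=1}^rw_j\Big(3w_j\,x_1^2x_2^2x_3^2-2(x_1^3+x_2^3+x_3^3)\Big)\frac{\partial}{\partial w_j}.
\]
The series $g_i(\x,w_1)$ for $i=1,2,3$, together with $g_1(\x,w_j)$ for $2\leq j\leq r$, are $q$ independent formal first integrals.

Let $g$ be a holomorphic first integral, and set $y_j=w_jx_1^2x_2^2x_3^2$. The polynomial vector fields $\eta_j=y_jw_j\,\partial/\partial w_j$ vanish at the origin. Away from the coordinate hyperplanes, the $z_i$ and the $1/y_j$ are local coordinates in which $\xi_r$ is constant and $\eta_j=-\partial/\partial(1/y_j)$. So the $\eta_j$ commute with $\xi_r$, and all the derivatives $\eta^\beta g$, for $\beta\in\N^r$, are holomorphic first integrals. The subspace $\{w_1=\cdots=w_r\}$ is invariant, and $\xi_r$ restricts to $\xi$ on it. By Part (1), $\eta^\beta g$ is constant on this subspace, and the constant is zero if $\beta\neq0$. Taylor's formula in the variables $1/y_j$, at the generic points of the subspace, shows that $g$ is constant.

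For $n>q+1$, add coordinates $u_1,\ldots,u_{n-q-1}$, and take the foliation generated by $\xi_r$ and the $\partial/\partial u_l$. It has the same first integrals as $\xi_r$. \qed

\end{document}
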